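\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Universality of blow-up for 1D NLS with point nonlinearity]{Universality of supercritical blow-up for the 1D nonlinear Schr\"odinger equation with point nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing equation
$$i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^{p-1}\psi=0$$
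on the line, in the whole $L^2$ supercritical range $p>3$. Holmer and Liu constructed self-similar blow-up solutions of finite energy. We prove that their profile is unique for each $p$, and that \emph{every} finite energy solution that blows up in finite time converges to it in self-similar variables, at a power rate. No smallness or symmetry is assumed. The set of blow-up data is open, the blow-up time is continuous, and global $H^1$ solutions are bounded. The proofs rest on a sign property of a quotient of gamma functions, which gives both a dissipation estimate in self-similar time and mode stability.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

The subject of this paper is the 1D nonlinear Schr\"odinger equation (NLS) with focusing point nonlinearity
\begin{equation}
\label{E:NLS}
i\partial_t\psi+\partial_x^2\psi+\delta F(\psi)=0\,,\qquad F(q)=|q|^{p-1}q\,,
\end{equation}
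where $\delta$ is the Dirac mass at $x=0$. Thus $\psi$ evolves freely away from the origin, where it is continuous and $\psi_x$ jumps by $-F(\psi(0,t))$. The equation is invariant under phase rotation and under $\psi\mapsto\lambda^{1/(p-1)}\psi(\lambda x,\lambda^2t)$. Throughout, $p>3$ and
$$\sigma_c=\frac12-\frac1{p-1}\in(0,\tfrac12)\,,\qquad a=\frac1{2(p-1)}=\frac14-\frac{\sigma_c}2\,.$$
The critical space is $\dot H^{\sigma_c}$. The conserved energy
$$E(\psi)=\tfrac12\|\psi_x\|_{L^2}^2-\tfrac1{p+1}|\psi(0)|^{p+1}$$
is defined on the Hilbert space
$$X=\{\phi\in H^1_{\rm loc}(\R):\phi'\in L^2\}\,,\qquad \|\phi\|_X^2=|\phi(0)|^2+\|\phi'\|_{L^2}^2\,,$$
which contains $H^1$ and $L^\infty\cap\dot H^1$. Each $\psi_0\in X$ generates a solution on a maximal interval $[0,T)$, $T=T(\psi_0)$; see \S\ref{S:local}. For $H^1$ data this is due to Adami \& Teta \cite{AT}, and the mass $\|\psi\|_{L^2}^2$ is then conserved too.

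Holmer \& Liu \cite{HL2} showed that self-similar solutions in $L^\infty\cap\dot H^1$ correspond to the real numbers $b$ for which $m(a+ib)$ is real and positive, where
\begin{equation}
\label{E:m}
m(\zeta)=2e^{-i\pi/4}\,\frac{\Gamma(\zeta+\frac12)}{\Gamma(\zeta)}\,.
\end{equation}
(In their notation $m=\sqrt2A$ and $b=\kappa/2h$.) Their main theorem states that for each $h>0$ there is a unique $\sigma=\sigma(h)\in(0,1)$ with $m(\frac14-\frac\sigma2+\frac i{2h})>0$, and that there is none if $h$ is replaced by $-h$. They found the asymptotics of $\sigma(h)$ at $0$ and $\infty$, and observed numerically that it is monotone. We begin by proving this.

\begin{theorem}[uniqueness of the profile]
\label{T:profile}
For each $0<\sigma<\frac12$ there is exactly one real $b=b(\sigma)$ such that $m(\frac14-\frac\sigma2+ib)$ is real and positive. It is the solution of
\begin{equation}
\label{E:b}
\sigma\int_0^{\pi/2}\frac{e^{4b\vartheta}-1}{(\sin2\vartheta)^\sigma\sin\vartheta}\,d\vartheta=\sqrt\pi\,\frac{\Gamma(1-\sigma)}{\Gamma(\frac12-\sigma)}\,.
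\end{equation}
The function $b$ is a decreasing bijection of $(0,\frac12)$ onto $(0,\infty)$. Hence $\sigma(h)$ is an increasing bijection of $(0,\infty)$ onto $(0,\frac12)$.
\end{theorem}

The proof is in \S\ref{S:profile}. From now on $b=b(\sigma_c)$, and
\begin{equation}
\label{E:eta}
z=a+ib\,,\quad \rho=m(z)^{1/(p-1)}\,,\quad \eta(y)=\rho^p\int_0^\infty\frac{e^{-y^2/4r}}{\sqrt{4\pi r}}\,(1-ir)^{-z-\frac12}\,dr\,.
\end{equation}
We check in \S\ref{S:profile} that $\eta\in L^\infty\cap\dot H^1$, that $\eta(0)=\rho$, and that
$$\Psi(x,t)=(-t)^{-z}\,\eta\big(x/\sqrt{-t}\big)\,,\qquad t<0\,,$$
solves \eqref{E:NLS}. This is the solution of \cite{HL2}, in a different normalization. It has infinite mass. Our main result is that it nevertheless describes every singularity.

\begin{theorem}[universality of self-similar blow-up]
\label{T:main}
For each $p>3$ there is $\gamma>0$ with the following property. If $\psi_0\in X$ and $T=T(\psi_0)<\infty$, then there are $\theta\in\R$ and $C<\infty$ such that, for $0\le t<T$,
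$$\psi(x,t)=\frac{e^{i\theta}}{(T-t)^{z}}\,\big[\eta+\varepsilon(t)\big]\Big(\frac x{\sqrt{T-t}}\Big)\,,\qquad \|\varepsilon(t)\|_X\le C(T-t)^\gamma\,.$$
If $\psi_0$ is bounded, in particular if $\psi_0\in H^1$, then also $\|\varepsilon(t)\|_{L^\infty}\le C(T-t)^\gamma$.
\end{theorem}

In particular
$$(T-t)^a|\psi(0,t)|\to\rho\,,\qquad (T-t)^{(1-\sigma_c)/2}\|\psi_x(t)\|_{L^2}\to\|\eta'\|_{L^2}\,,$$
so there is no type II blow-up. The theorem applies, for example, to all $H^1$ data of negative energy, since these blow up in finite time \cite[Theorem 1.4]{HL1}. Our argument does not give an explicit value of $\gamma$. For data of finite mass we can also describe the solution at time $T$.

\begin{theorem}[form of the singularity]
\label{T:singularity}
In Theorem \ref{T:main}, let $\psi_0\in H^1$. As $t\nearrow T$, $\psi(t)$ converges in $L^2$ to a function $\psi^*$ with
$$\psi^*-e^{i\theta}c_\infty|x|^{-2z}\in H^{\sigma_c+\gamma}_{\rm loc}\,,\qquad c_\infty=\frac{\rho^p\,4^z\,\Gamma(z)}{2\sqrt\pi}\,e^{\frac{i\pi}2(z+\frac12)}\,.$$
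Moreover $\|\psi(t)\|_{\dot H^{\sigma_c}}=c_*|\log(T-t)|^{1/2}+O(1)$, where $c_*>0$ depends only on $p$.
\end{theorem}

\begin{theorem}[stability of blow-up]
\label{T:stable}
Let $p>3$.
\begin{enumerate}
\item If $\psi_{0,n}\rightharpoonup\psi_0$ weakly in $X$, then $T(\psi_{0,n})\to T(\psi_0)$ in $(0,\infty]$. If $T(\psi_0)<\infty$, the phases $e^{i\theta}$ of Theorem \ref{T:main} also converge. In particular the set of blow-up data is open in $X$, in $L^\infty\cap\dot H^1$, and in $H^1$.
\item If $\psi_0\in H^1$ and $T(\psi_0)=\infty$, then $\sup_{t\ge0}\|\psi(t)\|_{H^1}<\infty$.
\end{enumerate}
\end{theorem}

The proofs of Theorems \ref{T:main}--\ref{T:stable} are completed in \S\ref{S:proofs}. Together they show that $\Psi$ is asymptotically stable modulo phase and time translation, and that an $H^1$ solution either stays bounded for all $t\geq 0$ or blows up like $\Psi$.

For \eqref{E:NLS} with $p>3$, earlier work gives a lower bound on the blow-up rate \cite{HL1} and criteria for blow-up and for scattering \cite{HL1,AFH,Ard}. We know of no earlier determination of the rate or profile of an $H^1$ blow-up solution. For the standard NLS in the slightly supercritical range, Merle, Rapha\"el \& Szeftel \cite{MRS10} constructed stable self-similar dynamics, Bahri, Martel \& Rapha\"el \cite{BMR} constructed profiles, and Li \cite{Li1,Li2} proved their asymptotic stability. Profiles away from that range were obtained in \cite{DS,DF,DL}, and a logarithmic lower bound for the critical norm in \cite{MR}. Universality as in Theorem \ref{T:main} is false for the standard equation in higher dimensions, because of collapsing rings \cite{MRS14}.

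Here is the idea of the proof. Put $s=-\log(T-t)$ and $v(s)=(T-t)^a\psi(0,t)$. Up to a forcing term, \eqref{E:NLS} reduces to the scalar equation $m(a+\partial_s)v=F(v)$. Take the real inner product with $(\partial_s-ib)v$. The nonlinearity contributes only a total derivative, while the linear part gives
$$\frac1{2\pi}\int(\xi-b)\,\Im m(a+i\xi)\,|\hat v(\xi)|^2\,d\xi\,.$$
We show that $\Im m(a+i\xi)$ has the sign of $\xi-b$. So this integral acts as a dissipation, which drives $v$ to a multiple of $e^{ibs}$ (\S\S\ref{S:apriori}--\ref{S:convergence}). The same sign property gives mode stability (\S\ref{S:linear}), and hence the rate of convergence (\S\ref{S:nonlinear}).

The scheme of dissipation in similarity variables is that of Giga \& Kohn \cite{GK} for the heat equation and Merle \& Zaag \cite{MZ} for the wave equation. Pairing a convolution equation with a first order multiplier and using Plancherel's theorem is Popov's method \cite{Pop}; see \cite{GLS} for this and for the resolvent theory used in \S\ref{S:linear}. Removing the symmetry modes by adjusting the blow-up parameters, as in \S\ref{S:nonlinear}, is also a known device; see for instance \cite{DS12}.

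\section{Uniqueness of the profile}
\label{S:profile}

This section contains the proof of Theorem \ref{T:profile} and the facts about $m$ and $\Psi$ that are needed later. We write $\hat u(\xi)=\int e^{-i\xi s}u(s)\,ds$ for the Fourier transform in any variable. Let $J(\sigma,b)$ denote the left side of \eqref{E:b} minus the right side.

\begin{lemma}
\label{L:formula}
Let $0<\sigma<\frac12$, $\alpha=\frac14-\frac\sigma2$, and $\zeta=\alpha+i\xi$ with $\xi\in\R$. Then $\Im m(\zeta)=\frac14c(\zeta)J(\sigma,\xi)$, where $c$ is smooth and positive. Also $\Re m(\zeta)>0$ for $\xi\ge0$.
\end{lemma}

\begin{proof}
Write
$$\frac{\Gamma(\zeta+\frac12)}{\Gamma(\zeta)}=\frac{\zeta\,|\Gamma(\zeta+\frac12)|^2}{\Gamma(\zeta+1)\Gamma(\bar\zeta+\frac12)}\,.$$
Cauchy's beta integral \cite[5.12.5]{DLMF} is
$$\int_{-\pi/2}^{\pi/2}(2\cos\phi)^{x+y-2}e^{i(x-y)\phi}\,d\phi=\frac{\pi\,\Gamma(x+y-1)}{\Gamma(x)\Gamma(y)}\,,\qquad\Re(x+y)>1\,.$$
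Take $x=\zeta+1$, $y=\bar\zeta+\frac12$ and substitute $\phi=\frac\pi2-2\vartheta$. With $W=(\sin2\vartheta)^{-\sigma}$, this gives
$$m(\zeta)=c(\zeta)\int_0^{\pi/2}We^{4\xi\vartheta}\,\zeta e^{-i\vartheta}\,d\vartheta\,,\qquad c(\zeta)=\frac{2^{2-\sigma}e^{-\pi\xi}|\Gamma(\zeta+\frac12)|^2}{\pi\,\Gamma(1-\sigma)}\,.$$
Since $\Re(\zeta e^{-i\vartheta})=\alpha\cos\vartheta+\xi\sin\vartheta$, the last assertion follows. For the imaginary part, use
$$4\xi e^{4\xi\vartheta}=(e^{4\xi\vartheta}-1)'\,,\qquad (W\cos\vartheta)'=-W\Big(4\alpha\sin\vartheta+\frac\sigma{\sin\vartheta}\Big)$$
and integrate by parts. The boundary terms vanish because $\sigma<1$, and we find
$$4\int_0^{\pi/2}We^{4\xi\vartheta}(\xi\cos\vartheta-\alpha\sin\vartheta)\,d\vartheta=\sigma\int_0^{\pi/2}W\frac{e^{4\xi\vartheta}-1}{\sin\vartheta}\,d\vartheta-4\alpha\int_0^{\pi/2}W\sin\vartheta\,d\vartheta\,.$$
The last term is $(1-2\sigma)2^{-\sigma-1}B(1-\frac\sigma2,\frac12-\frac\sigma2)$. By the duplication formula this is the right side of \eqref{E:b}.
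\end{proof}

\begin{proof}[Proof of Theorem \ref{T:profile}]
We have $\partial_\xi J>0$ for all real $\xi$, $J(\sigma,0)<0$, and $J\to\infty$ as $\xi\to\infty$. So $J(\sigma,\cdot)$ has exactly one zero $b(\sigma)$. It is positive and smooth in $\sigma$, and $m$ is positive there by Lemma \ref{L:formula}. For $\xi>0$, $J$ is strictly increasing in $\sigma$, because $\sigma(\sin2\vartheta)^{-\sigma}$ increases with $\sigma$ and $\Gamma(x+\frac12)/\Gamma(x)$ increases with $x>0$. Hence $b$ is strictly decreasing. The right side of \eqref{E:b} tends to $1$ as $\sigma\to0$ and to $0$ as $\sigma\to\frac12$, which forces $b\to\infty$ and $b\to0$ respectively. By the uniqueness result of \cite{HL2} quoted above, $\sigma(h)=b^{-1}(1/2h)$.
\end{proof}

Define $\omega(\xi)=\langle\xi\rangle^{-3/2}$ for $\xi\ge0$ and $\omega(\xi)=\langle\xi\rangle^{-1/2}$ for $\xi<0$.

\begin{lemma}[sign property]
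\label{L:sign}
Let $\alpha$ lie in a compact subset of $(0,\frac14)$, and let $\beta=b(\frac12-2\alpha)$. Then $\partial_\xi\Im m(\alpha+i\xi)>0$ at $\xi=\beta$. Uniformly in $\alpha$ and $\xi\in\R$, we have $|m(\alpha+i\xi)|\sim\langle\xi\rangle^{1/2}$ and
$$(\xi-\beta)\,\Im m(\alpha+i\xi)\ge c\,(\xi-\beta)^2\omega(\xi)\,,\qquad c>0\,.$$
\end{lemma}

\begin{proof}
For bounded $\xi$ this follows from Lemma \ref{L:formula} and $\partial_\xi J>0$. For large $|\xi|$ use Stirling's formula \cite[5.11.13]{DLMF} in the form
\begin{equation}
\label{E:Stirling}
m(\zeta)=2e^{-i\pi/4}\zeta^{1/2}\Big(1-\frac1{8\zeta}+O(|\zeta|^{-2})\Big)\,,\qquad\Re\zeta\ge0\,.
\end{equation}
It gives $\Im m=(\frac14-\alpha)\xi^{-1/2}+O(\xi^{-3/2})$ as $\xi\to+\infty$, and $\Im m=-2|\xi|^{1/2}+O(1)$ as $\xi\to-\infty$.
\end{proof}

We now verify the claims about $\Psi$. A beta integral gives $\eta(0)=\rho^p/m(z)=\rho$. By \eqref{E:eta},
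\begin{equation}
\label{E:Psi}
\begin{aligned}
\Psi(x,t)&=\rho^p\int_0^\infty\frac{e^{-x^2/4r}}{\sqrt{4\pi r}}(-t-ir)^{-z-\frac12}\,dr\,,\\
\hat\Psi(k,t)&=\rho^p\int_0^\infty e^{-k^2r}(-t-ir)^{-z-\frac12}\,dr\,.
\end{aligned}
\end{equation}
Hence
\begin{equation}
\label{E:Psi-bound}
|\hat\Psi(k,t)|\le C\min\big(|k|^{2a-1},\,|t|^{-a-\frac12}k^{-2}\big)\,,
\end{equation}
so $\hat\Psi\in L^1_k$, $k\hat\Psi\in L^2_k$, and $\Psi(t)\in L^\infty\cap\dot H^1$. On functions of $-t-ir$ we have $i\partial_t=\partial_r$. Integrating by parts in $r$,
$$i\partial_t\hat\Psi-k^2\hat\Psi=-\rho^p(-t)^{-z-\frac12}=-F(\Psi(0,t))\,,$$
which is \eqref{E:NLS}.

\section{Local theory and self-similar variables}
\label{S:local}

We use the following standard facts without comment. On an interval, $H^r\subset C^{r-1/2}$ for $\frac12<r<1$, and $F$ preserves bounded subsets of $H^r\cap L^\infty$ for $0<r<1$. Indicator functions of intervals are uniformly bounded multipliers on $H^r(\R)$ for $0\le r<\frac12$.

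The free group acts on $X$ by
$$(U(t)\phi)(x)=\phi(x)+\frac1{2\pi}\int e^{ikx}\,\frac{e^{-itk^2}-1}{ik}\,\widehat{\phi'}(k)\,dk\,.$$
The Cauchy--Schwarz inequality, and Plancherel's theorem in the variable $k^2$, give
\begin{equation}
\label{E:free}
\|U(t)\phi-U(t')\phi\|_{L^\infty}\le C|t-t'|^{1/4}\|\phi'\|_{L^2}\,,\qquad \|(U(t)\phi)(0)\|_{\dot H^{3/4}_t}\le C\|\phi'\|_{L^2}\,.
\end{equation}
Let $\cD[f](t)=i\int_0^tU(t-t')\delta\,f(t')\,dt'$. Its Fourier transform in $x$ is $ie^{-itk^2}\widehat{\one_{[0,t]}f}(-k^2)$. Therefore, if $f$ is supported in an interval $I$,
\begin{equation}
\label{E:Duhamel}
\|\partial_x\cD[f](t)\|_{L^2}\le C\|\one_{[0,t]}f\|_{\dot H^{1/4}}\,,\qquad\|\cD[f](t)\|_{L^2}\le C|I|^{1/4}\|f\|_{L^2}\,.
\end{equation}
For the second bound, split the integral at $k^2=|I|^{-1}$.

A solution of \eqref{E:NLS} is a function $\psi\in C([0,T);X)$ such that
$$\psi(t)=U(t)\psi_0+\cD[F(q)](t)\,,\qquad q(t)=\psi(0,t)\,.$$
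Put $q_0(t)=(U(t)\psi_0)(0)$. Evaluating at $x=0$, we see that $q$ solves the Volterra equation
\begin{equation}
\label{E:Volterra}
q=\varphi+\cI F(q)\,,\qquad\cI f(t)=c_0\int_0^t\frac{f(t')}{\sqrt{t-t'}}\,dt'\,,\qquad c_0=\frac{e^{i\pi/4}}{2\sqrt\pi}\,,
\end{equation}
with $\varphi=q_0$. For any continuous $\varphi$, the contraction principle gives a unique maximal continuous solution of \eqref{E:Volterra}, which is unbounded if its lifespan $T$ is finite. If $\varphi_n\to\varphi$ locally uniformly, then the weakly singular Gronwall inequality gives $\liminf T_n\ge T$ and $q_n\to q$ locally uniformly on $[0,T)$. We extend $q$ to $t<0$ by setting $q=q_0$ there.

\begin{lemma}[local theory in $X$]
\label{L:local}
Each $\psi_0\in X$ generates a unique maximal solution. Its lifespan $T$ is that of \eqref{E:Volterra}, its energy is conserved, and $q\in H^{3/4}_{\rm loc}(-\infty,T)$. For each $B>0$ there are $t_B,C_B>0$ such that $\|\psi_0\|_X\le B$ implies $T>t_B$ and $\|q\|_{H^{3/4}(0,t_B)}\le C_B$. For small $B$ one can take $t_B=1$.
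\end{lemma}

\begin{proof}
By \eqref{E:free}, the contraction argument gives $t_B$ and a bound for $q$ in $L^\infty(0,t_B)$. Suppose that $q$ is bounded on $[0,t_1]$. On compact time intervals $\cI$ is convolution with a kernel whose Fourier transform is $O(\langle\cdot\rangle^{-1/2})$, so it gains half a derivative. Thus $q\in H^{1/2}(0,t_1)$, and $\one_{[0,t]}F(q)$ is bounded in $H^{3/8}(\R)$ uniformly in $t\le t_1$. Using the equation again, $q$ is in $H^{3/4}$ on bounded intervals up to $t_1$. All bounds depend only on $\|\psi_0\|_X$, $t_1$ and $\sup_{[0,t_1]}|q|$.

By interpolation between $L^2$ and $H^{3/8}$, the function $\one_{[0,t]}F(q)\in H^{1/4}$ is continuous in $t$ and in $\psi_0\in X$. By \eqref{E:Duhamel}, so is $\psi(t)\in X$. Energy is conserved for $H^1$ data \cite{AT}, and $H^1$ is dense in $X$, so it is conserved in general.
\end{proof}

To pass to self-similar variables, fix $T'>0$ and let $\tau=T'-t=e^{-s}$. For $\Re\zeta>0$ define
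$$K_\zeta(s)=c_0\,e^{-\zeta s}(1-e^{-s})^{-1/2}\,\one_{s>0}\,.$$
A change of variables and a beta integral give, for $f$ supported in $t\ge0$ and $\Re(\zeta+\mu)>0$,
\begin{equation}
\label{E:kernel}
\tau^\zeta\,\cI f=K_\zeta*\big(\tau^{\zeta+\frac12}f\big)\,,\qquad\int_0^\infty e^{-\mu s}K_\zeta(s)\,ds=\frac1{m(\zeta+\mu)}\,,
\end{equation}
where the convolution is in $s$. Note also that $\tau^{z+\frac12}F(q)=F(\tau^zq)$.

\section{The dissipation estimate}
\label{S:apriori}

In this section and the next, $\psi$ is a solution with finite lifespan, rescaled so that $T=1$. Constants may depend on $\psi_0$. Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[0,1]$, and put
$$w(s)=e^{-zs}\chi(e^{-s})\,q(1-e^{-s})\,,\qquad s\in\R\,.$$
For $s\ge0$ this is $(1-t)^zq(t)$, and our goal is to show that it converges. Let $\nu_0=\frac12(\frac14-a)$.

\begin{proposition}
\label{P:apriori}
We have $\partial_sw\in H^{-3/4}(\R)$, and
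\begin{equation}
\label{E:Abel}
\sup_{0<\nu\le\nu_0}\ \nu\int_0^\infty e^{-2\nu s}|w(s)|^{p+1}\,ds<\infty\,.
\end{equation}
\end{proposition}

\begin{proof}
We center the self-similar variables at a time $T'\in[\frac12,1)$, where the solution is still regular, and prove bounds that are uniform in $T'$. Let $a\le\alpha\le a+\nu_0$, and let $\beta$ be as in Lemma \ref{L:sign}. The constants $c,C$ below are independent of $T'$ and $\alpha$.

\emph{Step 1: the equation.} Set $S_\alpha f(s)=e^{-\alpha s}\chi(e^{-s})f(T'-e^{-s})$. For $\frac12<r<1$,
\begin{equation}
\label{E:S}
\|S_\alpha f\|_{H^r(\R)}\le C\|f\|_{H^r(-2,T')}\,,
\end{equation}
and likewise for $S_{\alpha+1/2}$. Indeed, on $j<s<j+2$ the change of variables is a fixed diffeomorphism followed by a dilation by $e^{-j}$ and a translation. So $f(T'-e^{-s})$ has $H^r$ norm at most $C(\|f\|_{L^\infty}+e^{-j(r-1/2)}\|f\|_{H^r})$ there, and the factor $e^{-\alpha s}$ makes the sum over $j$ converge. Put
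$$v=S_\alpha q\,,\qquad v_0=S_\alpha q_0\,,\qquad g=\one_{s>-\log T'}\,S_{\alpha+1/2}F(q)\,.$$
By Lemma \ref{L:local} and \eqref{E:S}, $v,v_0\in H^{3/4}(\R)$ and $g\in H^{1/4}(\R)$. By \eqref{E:Volterra} and \eqref{E:kernel}, $v=v_0+K_\alpha*g$ on all of $\R$. That is,
\begin{equation}
\label{E:Fourier}
\hat g(\xi)=m(\alpha+i\xi)\big(\hat v(\xi)-\hat v_0(\xi)\big)\,.
\end{equation}

\emph{Step 2: the free term.} We claim that
\begin{equation}
\label{E:v0}
\int\langle\xi\rangle\,\omega(\xi)^{-1}|\hat v_0(\xi)|^2\,d\xi\le C\,.
\end{equation}
For $\xi\le1$ the weight is $O(\langle\xi\rangle^{3/2})$, and \eqref{E:free} and \eqref{E:S} apply. For $\xi\ge1$ the weight is $O(\xi^{5/2})$, so it suffices to show $|\hat v_0(\xi)|\le C\xi^{-2}$. Write
$$q_0(t)=q_{\rm low}(t)+\frac1{2\pi}\int_{|k|>1}e^{-itk^2}\,\frac{\widehat{\psi_0'}(k)}{ik}\,dk\,.$$
The function $q_{\rm low}$ is smooth, so $\partial_s^2S_\alpha q_{\rm low}$ is bounded in $L^1$, and its contribution is $O(\xi^{-2})$. In the other term $\widehat{\psi_0'}/k$ is integrable on $|k|>1$. So it is enough to bound
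$$\int e^{i(k^2e^{-s}-\xi s)}\,e^{-\alpha s}\chi(e^{-s})\,ds$$
by $C\xi^{-2}$, uniformly in $k$. The derivative of the phase is $-\Phi$, where $\Phi=k^2e^{-s}+\xi$. Since $\Phi\ge\xi$ and $|\Phi'|,|\Phi''|\le\Phi$, two integrations by parts give the bound.

\emph{Step 3: the nonlinear term.} Let
$$N=\int_0^{T'}(T'-t)^{2\alpha-\frac12}|q(t)|^{p+1}\,dt\,.$$
The function $g\bar v$ is real, so $\Im\int\hat g\,\overline{\hat v}\,d\xi=0$. If $q$ is smooth, then with $\tau=T'-t$,
\begin{align*}
\frac1{2\pi}\Im\int\xi\,\hat g\,\overline{\hat v}\,d\xi&=\Re\int g\,\overline{\partial_sv}\,ds=\int_0^{T'}\tau^{2\alpha+\frac12}\,\partial_t\frac{|q|^{p+1}}{p+1}\,dt-\alpha N\\
&=-\frac{(T')^{2\alpha+\frac12}}{p+1}|q(0)|^{p+1}-\frac{p-1}{p+1}(\alpha-a)N\,.
\end{align*}
This computation does not use the equation, and the equality of its two ends extends to all $q\in H^{3/4}(-2,T')$. Indeed, if $q_n\to q$ in $H^{3/4}$, then $F(q_n)$ converges uniformly and is bounded in $H^{3/4}$, so it converges in $H^{5/8}$. By \eqref{E:S}, $v_n\to v$ in $H^{3/4}$ and $g_n\to g$ in $H^{1/4}$. We conclude that
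\begin{equation}
\label{E:nonlinear}
\frac1{2\pi}\Im\int(\xi-\beta)\,\hat g\,\overline{\hat v}\,d\xi\le-\frac{p-1}{p+1}(\alpha-a)N\,.
\end{equation}

\emph{Step 4: conclusion.} The quantity $Q=\int(\xi-\beta)^2\omega|\hat v|^2\,d\xi$ is finite, since $v\in H^{3/4}$. Insert \eqref{E:Fourier} into \eqref{E:nonlinear}, and apply Lemma \ref{L:sign} and \eqref{E:v0}:
$$cQ+c(\alpha-a)N\le\int|\xi-\beta|\,\langle\xi\rangle^{1/2}|\hat v_0|\,|\hat v|\,d\xi\le CQ^{1/2}\,.$$
Hence $Q+(\alpha-a)N\le C$.

For $\alpha=a$ we have $\beta=b$, so $\partial_s(e^{-ibs}v)$ is bounded in $H^{-3/4}(\R)$. As $T'\nearrow1$, $e^{-ibs}v\to w$ locally uniformly, and therefore $\partial_sw\in H^{-3/4}(\R)$. For $\alpha=a+\nu$, Fatou's lemma gives
$$\nu\int_0^1(1-t)^{2\alpha-\frac12}|q|^{p+1}\,dt\le C\,.$$
Since $(p+1)a=2a+\frac12$, this is \eqref{E:Abel}.
\end{proof}

\section{The blow-up rate}
\label{S:convergence}

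Proposition \ref{P:apriori} controls $w$ only in weak norms. Energy conservation converts this into pointwise control, because it bounds $\|\psi(t)\|_X$ in terms of $|q(t)|$ alone.

\begin{lemma}
\label{L:restart}
We have $\liminf_{s\to\infty}|w(s)|>0$. For each $B$ there are $s_B,C_B>0$ such that, if $s_1\ge0$ and $|w(s_1)|\le B$, then $\|w\|_{H^{3/4}(s_1,s_1+s_B)}\le C_B$ and
\begin{equation}
\label{E:restart}
\Big|w(s)-\int_{s_1}^sK_z(s-s')F(w(s'))\,ds'\Big|\le C_Be^{-a(s-s_1)}\qquad\text{for all }s\ge s_1\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_1=e^{-s_1}$ and $t_1=1-\tau_1$. The solution $\tilde\psi(x,t)=\tau_1^z\psi(\sqrt{\tau_1}\,x,t_1+\tau_1t)$ has lifespan $1$, and its value at $x=0$ is
\begin{equation}
\label{E:rescaled}
\tilde q(t)=\tau_1^zq(t_1+\tau_1t)=(1-t)^{-z}\,w\big(s_1-\log(1-t)\big)\,.
\end{equation}
By energy conservation,
$$\|\tilde\psi(\cdot,0)\|_X^2=|w(s_1)|^2+\tfrac2{p+1}|w(s_1)|^{p+1}+2E(\psi_0)\,\tau_1^{2a+\frac12}\,.$$
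By the last assertion of Lemma \ref{L:local}, this quantity is bounded below, which gives the first claim. If $|w(s_1)|\le B$ it is bounded above, and Lemma \ref{L:local} gives the $H^{3/4}$ bound. In that case the free term in the Volterra equation for $\tilde q$ is bounded on $[0,1]$, by \eqref{E:free}. Multiplying that equation by $(1-t)^z$ and using \eqref{E:kernel} gives \eqref{E:restart}.
\end{proof}

\begin{proposition}
\label{P:limit}
As $s\to\infty$, $|w(s)|\to\rho$ and $w(s+\cdot)-w(s)\to0$ locally uniformly.
\end{proposition}

\begin{proof}
By Proposition \ref{P:apriori}, $u=(1+\partial_s)^{-1}\partial_sw$ belongs to $L^2(\R)$. Put $\ell=w-u$. Then
$$w=\ell+u\,,\qquad\ell'=u\in L^2(\R)\,,$$
and in particular $\ell$ is continuous. If $|\ell(s)|\to\infty$, then $\int_s^{s+1}|w|^{p+1}\to\infty$, contrary to \eqref{E:Abel}. So $\liminf|\ell|<\infty$.

Suppose that $s_n\to\infty$ and $\ell(s_n)\to c\in\C$. Then $w_n=w(s_n+\cdot)\to c$ in $L^2_{\rm loc}$. Let $B=|c|+1$ and fix a compact interval. For large $n$, each of its subintervals of length $s_B/4$ contains a point where $|w_n|\le B$. By Lemma \ref{L:restart}, the $w_n$ are therefore eventually bounded in $C^{1/4}$ on each compact interval. Hence $w_n\to c$ locally uniformly, and $c\ne0$ by the same lemma. Apply \eqref{E:restart} with $s=s_n$ and $s_1=s_n-L$, and let $n\to\infty$:
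$$\Big|c-F(c)\int_0^LK_z(s)\,ds\Big|\le C_Be^{-aL}\,.$$
Letting $L\to\infty$ gives $F(c)=m(z)c$, so $|c|=\rho$.

The set of limit points of $|\ell|$ in $[0,\infty]$ is connected. It contains a finite point, and every finite point in it equals $\rho$. Thus $|\ell|\to\rho$. Every sequence $s_n\to\infty$ now has a subsequence to which the previous paragraph applies, and the proposition follows.
\end{proof}

\section{Mode stability}
\label{S:linear}

We next linearize at the self-similar solution. Let $P=\frac{p+1}2$ and $R=\frac{p-1}2$. The derivative of $F$ at $1$ is $Lu=Pu+R\bar u$. Identify $\C$ with $\R^2$, and let $\cK(s)$ be the real $2\times2$ matrix of the map $u\mapsto m(z)K_z(s)Lu$. The linearized equation on $s\ge0$ is
\begin{equation}
\label{E:linear}
u=Y+\cK*u\,.
\end{equation}
Let $\tilde\cK(\mu)$ be the Laplace transform of $\cK$, and set
$$m_+(\mu)=\frac{m(z+\mu)}{m(z)}\,,\qquad m_-(\mu)=\overline{m_+(\bar\mu)}\,.$$
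These functions are holomorphic and have no zeros in $\Re\mu>-a$. Computing in the coordinates $(u,\bar u)$ and using \eqref{E:kernel},
$$\det\big(I-\tilde\cK(\mu)\big)=\frac{D(\mu)}{m_+(\mu)m_-(\mu)}\,,\qquad D=(m_+-P)(m_--P)-R^2\,.$$

\begin{proposition}[mode stability]
\label{P:modes}
For every $p>3$, the only zeros of $D$ in $\Re\mu\ge0$ are $0$ and $1$, and both are simple.
\end{proposition}

\begin{proof}
We have $m_\pm(0)=1$ and $m_+(1)=1+\frac1{2z}$. Since $P-1=R$ and $4Ra=1$, it follows that $D(0)=0$ and $D(1)=|\frac1{2z}-R|^2-R^2=0$. By Lemma \ref{L:sign},
$$D'(0)=-2R\,\Re m_+'(0)=-\frac{2R}{m(z)}\,\partial_\xi\Im m(a+i\xi)\Big|_{\xi=b}<0\,.$$
By \eqref{E:Stirling},
\begin{equation}
\label{E:D-large}
D(\mu)=4m(z)^{-2}\mu\,\big(1+O(|\mu|^{-1/2})\big)\qquad\text{as }|\mu|\to\infty\,,\ \Re\mu>-a\,.
\end{equation}

Let $\nu>0$. By Lemma \ref{L:sign}, both $m_+(i\nu)-P$ and $m_-(i\nu)-P$ lie in the open upper half plane. Their product is therefore not in $[0,\infty)$, and so neither is $D(i\nu)$. Thus $D(i\nu)$ has a continuous argument with values in $(0,2\pi)$. This argument tends to $\frac{3\pi}2$ as $\nu\to0$ and to $\frac\pi2$ as $\nu\to\infty$.

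Consequently the holomorphic function $D(\mu)/\mu$ has no zero on the imaginary axis, and its argument increases by $\pi$ as $\mu$ descends from $i\infty$ to $0$. Since $D(\bar\mu)=\overline{D(\mu)}$, it increases by $\pi$ again from $0$ to $-i\infty$. By \eqref{E:D-large}, $D(\mu)/\mu$ tends to a positive constant at infinity. The argument principle shows that it has exactly one zero in $\Re\mu>0$, counted with multiplicity. That zero is $\mu=1$.
\end{proof}

By \eqref{E:D-large} we can fix $\gamma_0\in(0,a/2)$ such that $D$ has no other zero in $\Re\mu\ge-2\gamma_0$. Let $\mathcal C$ be the real Banach space of continuous functions $Y:[0,\infty)\to\C$ with $\|Y\|_{\mathcal C}=\sup_se^{\gamma_0s}|Y(s)|<\infty$.

\begin{lemma}
\label{L:resolvent}
There are bounded real-linear maps $\cG:\mathcal C\to\mathcal C$ and $\lambda_0,\lambda_1:\mathcal C\to\R$ such that, for $Y\in\mathcal C$, the unique continuous solution of \eqref{E:linear} is
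$$u(s)=\cG Y(s)+\lambda_0(Y)\,i+\lambda_1(Y)\,ze^s\,.$$
\end{lemma}

\begin{proof}
The solution is $u=Y+\cR*Y$, where $\cR=\sum_{n\ge1}\cK^{*n}$. The series converges in $L^1(e^{-\Lambda s}ds)$ for large $\Lambda$. The Laplace transform of $\cR-\cK-\cK*\cK$ is $\tilde\cK^3(I-\tilde\cK)^{-1}$. In $\Re\mu\ge-2\gamma_0$ it is $O(|\mu|^{-3/2})$ at infinity, and its only singularities are simple poles at $j=0,1$. The residues $\Pi_j$ are real matrices with $(I-\tilde\cK(j))\Pi_j=0$. Shifting the inversion contour to $\Re\mu=-2\gamma_0$ gives
$$\cR(s)=\Pi_0+e^s\Pi_1+\cR_-(s)\,,\qquad e^{\gamma_0s}\cR_-\in L^1(0,\infty)\,.$$
The kernel of $I-\tilde\cK(j)$ is one-dimensional, since the determinant has a simple zero at $j$. As $Li=i$ and $Lz=z+\frac12=m_+(1)z$, this kernel is $\R i$ for $j=0$ and $\R z$ for $j=1$. We can therefore define $\lambda_0$ and $\lambda_1$ by
$$\lambda_0(Y)\,i=\Pi_0\int_0^\infty Y(s)\,ds\,,\qquad\lambda_1(Y)\,z=\Pi_1\int_0^\infty e^{-s}Y(s)\,ds\,.$$
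What remains is
$$\cG Y(s)=Y(s)+\cR_-*Y(s)-\Pi_0\int_s^\infty Y(s')\,ds'-\Pi_1\int_s^\infty e^{s-s'}Y(s')\,ds'\,,$$
and this operator is bounded on $\mathcal C$.
\end{proof}

\section{Nonlinear stability for the Volterra equation}
\label{S:nonlinear}

For $(T,\theta)$ near $(1,0)$, define
$$q_{T,\theta}(t)=e^{i\theta}\rho\,(T-t)^{-z}\,,\qquad\varphi_{T,\theta}(t)=c_0\int_{-\infty}^0\frac{F(q_{T,\theta}(t'))}{\sqrt{t-t'}}\,dt'\quad(0\le t\le2)\,.$$
The map $(T,\theta)\mapsto\varphi_{T,\theta}\in C[0,2]$ is smooth. Since $\int K_z=1/m(z)=\rho^{1-p}$, we have
\begin{equation}
\label{E:family}
q_{T,\theta}=\varphi_{T,\theta}+\cI F(q_{T,\theta})\qquad\text{on }[0,T)\,.
\end{equation}
The next result needs the forcing to be close only in the uniform norm. This is the reason that weak convergence suffices in Theorem \ref{T:stable}.

\begin{proposition}
\label{P:stability}
There are $\epsilon_0,C>0$ such that the following holds. Let $\varphi\in C[0,2]$ and $\epsilon=\|\varphi-\varphi_{1,0}\|_{L^\infty}\le\epsilon_0$. Then the maximal solution $q$ of \eqref{E:Volterra} has lifespan $T<2$, and for some $\theta\in\R$,
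$$|T-1|+|\theta|\le C\epsilon\,,\qquad\Big|\frac{q(t)}{q_{T,\theta}(t)}-1\Big|\le C\epsilon\,(T-t)^{\gamma_0}\quad(0\le t<T)\,.$$
\end{proposition}

\begin{proof}
Treat $\Theta=(\theta,T-1)$ as a small parameter. We look for a solution of the form $q(t)=q_{T,\theta}(t)(1+u(s))$, where $t=T(1-e^{-s})$. By \eqref{E:kernel} and \eqref{E:family}, equation \eqref{E:Volterra} on $[0,T)$ is equivalent to
\begin{equation}
\label{E:u}
u=Y+\cK*u\,,\qquad Y=H+m(z)\,K_z*\big(F(1+u)-1-Lu\big)\,,
\end{equation}
where
$$H(s)=e^{-i\theta}\rho^{-1}T^ze^{-zs}\,(\varphi-\varphi_{T,\theta})\big(T(1-e^{-s})\big)\,.$$
Since $\gamma_0<a$ and continuous functions on $[0,2]$ are uniformly continuous, $H\in\mathcal C$ depends continuously on $\Theta$. For the same reasons,
\begin{equation}
\label{E:H}
H=-\theta Y_0+(T-1)Y_1+O(\epsilon)+o(|\Theta|)\qquad\text{in }\mathcal C\,,
\end{equation}
where the $o(|\Theta|)$ term is independent of $\varphi$, and
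$$Y_0=\frac{\partial_\theta\varphi_{T,\theta}}{q_{T,\theta}}\,,\qquad Y_1=-\frac{\partial_T\varphi_{T,\theta}}{q_{T,\theta}}\qquad\text{at }(T,\theta)=(1,0)\,,\ t=1-e^{-s}\,.$$
Differentiate \eqref{E:family} in $\theta$ and $T$ at fixed $t$, and divide by $q_{1,0}$. This shows that the solutions of \eqref{E:linear} with forcing $Y_0$ and $Y_1$ are $i$ and $ze^s$. By Lemma \ref{L:resolvent},
\begin{equation}
\label{E:dual}
\lambda_0(Y_0)=\lambda_1(Y_1)=1\,,\qquad\lambda_0(Y_1)=\lambda_1(Y_0)=0\,.
\end{equation}

Convolution with $K_z$ is bounded on $\mathcal C$, and $F(1+u)-1-Lu$ is smooth near $u=0$ and vanishes to second order. So for small $\epsilon$ and $\Theta$, the contraction principle gives a solution $u\in\mathcal C$ of $u=\cG Y$, with $Y$ as in \eqref{E:u}. It depends continuously on $\Theta$ and satisfies
$$\|u\|_{\mathcal C}\le C(\epsilon+|\Theta|)\,,\qquad\|Y-H\|_{\mathcal C}\le C(\epsilon+|\Theta|)^2\,.$$
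By \eqref{E:H} and \eqref{E:dual}, the continuous map
$$\Theta\mapsto\big(\theta+\lambda_0(Y),\ T-1-\lambda_1(Y)\big)$$
has modulus at most $C_1\epsilon+o(|\Theta|)$. For small $\epsilon$ it sends the disc $|\Theta|\le2C_1\epsilon$ into itself, so it has a fixed point by Brouwer's theorem. There $\lambda_0(Y)=\lambda_1(Y)=0$, and $u$ solves \eqref{E:u} by Lemma \ref{L:resolvent}. The corresponding $q$ is a continuous solution of \eqref{E:Volterra} on $[0,T)$ that is unbounded at $T$. By uniqueness it is the maximal solution.
\end{proof}

\section{Universality and stability of blow-up}
\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:main}]
By scaling we may take $T=1$.

\emph{Step 1: convergence at the origin.} For large $s_1$, let $\tau_1$, $t_1$, $\tilde q$ be as in \eqref{E:rescaled}, and let $\theta_1=\arg w(s_1)$. Then $e^{-i\theta_1}\tilde q$ is the maximal solution of \eqref{E:Volterra} with forcing
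\begin{equation}
\label{E:history}
\varphi^{s_1}(t)=e^{-i\theta_1}\Big(\tau_1^z\,q_0(t_1+\tau_1t)+c_0\int_{-t_1/\tau_1}^0\frac{F(\tilde q(t'))}{\sqrt{t-t'}}\,dt'\Big)\,,\qquad0\le t\le2\,.
\end{equation}
The first term is $O(\tau_1^a)$. By Proposition \ref{P:limit}, $w$ is bounded, and $e^{-i\theta_1}\tilde q(t')\to q_{1,0}(t')$ for each $t'<0$ as $s_1\to\infty$. The integrand is dominated by $C|t'|^{-1/2}(1-t')^{-a-1/2}$, independently of $t$ and $s_1$. Hence
\begin{equation}
\label{E:history-limit}
\varphi^{s_1}\to\varphi_{1,0}\quad\text{in }C[0,2]\qquad\text{as }s_1\to\infty\,.
\end{equation}
Apply Proposition \ref{P:stability} for one large value of $s_1$. The lifespan of $\tilde q$ is $1$, so we obtain $\theta\in\R$ with
\begin{equation}
\label{E:rate}
|w(s)-\rho e^{i\theta}|\le Ce^{-\gamma_0s}\,,\qquad s\ge0\,.
\end{equation}

\emph{Step 2: convergence in space.} Let $\gamma=\gamma_0/2$ and $d=F(q)-F(q_{1,\theta})$. Then
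\begin{equation}
\label{E:difference}
\psi(t)-e^{i\theta}\Psi(t-1)=U(t)\big(\psi_0-e^{i\theta}\Psi(-1)\big)+\cD[d](t)\,.
\end{equation}
For $0\le t\le1$ the first term on the right is bounded in $X$. It is also bounded in $L^\infty$ if $\psi_0$ is, by \eqref{E:free}. By \eqref{E:rate} and $\gamma<a$,
\begin{equation}
\label{E:sup}
\|\cD[d](t)\|_{L^\infty}\le C\int_0^t(t-t')^{-\frac12}(1-t')^{\gamma-a-\frac12}\,dt'\le C(1-t)^{\gamma-a}\,.
\end{equation}

To estimate the derivative, write $\cD[d]=\sum_{j\ge0}\cD_j$, where $\cD_j=\cD[\one_{I_j}d]$ and $I_j=[1-2^{-j},1-2^{-j-1})$. Consider the functions
$$r\mapsto2^{-j(a+\frac12)}\,d(1-2^{-j}r)\,,\qquad\tfrac12\le r\le1\,.$$
They are bounded in $H^{3/4}$, by Lemma \ref{L:restart} and the boundedness of $w$. They are $O(2^{-j\gamma_0})$ in $L^\infty$, by \eqref{E:rate}. By interpolation they are $O(2^{-j\gamma})$ in $H^{1/4}$. After rescaling, \eqref{E:Duhamel} gives the cases $r=0$ and $r=1$ of
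\begin{equation}
\label{E:dyadic}
\sup_{0\le t\le1}\|\cD_j(t)\|_{H^r}\le C\,2^{-j(\gamma+\frac12(\sigma_c-r))}\,,\qquad0\le r\le1\,,
\end{equation}
and the other cases follow by interpolation. Since $\cD_j(t)=0$ unless $2^{-j}>1-t$, summing with $r=1$ gives
$$\|\partial_x\cD[d](t)\|_{L^2}\le C(1-t)^{\gamma-a-\frac14}\,.$$
In passing from \eqref{E:difference} to $\varepsilon(t)$, values are multiplied in modulus by $(1-t)^a$, and the $\dot H^1$ norm by $(1-t)^{a+1/4}$. The theorem follows from the last bound and \eqref{E:sup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:singularity}]
Take $T=1$ and write $\psi(t)=U(t)\psi_0+\cD[d](t)+e^{i\theta}V(t)$, where
$$V(t)=\cD[F(q_{1,0})](t)=\Psi(t-1)-U(t)\Psi(-1)\,.$$
Each $\cD_j$ is continuous on $[0,1]$ with values in $H^1$. By \eqref{E:dyadic}, $\cD[d](t)$ converges in $H^{\sigma_c+\gamma}$ as $t\nearrow1$. Since $F(q_{1,0})\in L^1(0,1)$, $\hat V(k,t)$ is bounded and converges pointwise. By \eqref{E:Psi-bound} it is $O(\langle k\rangle^{2a-1})$, so it converges in $L^2$. This proves the existence of $\psi^*$. By \eqref{E:Psi} and dominated convergence, $\Psi(x,t)\to c_\infty|x|^{-2z}$ for $x\ne0$ as $t\nearrow0$. The first assertion now follows from \eqref{E:difference}.

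Let $\tau=1-t$. Up to terms that are bounded in $\dot H^{\sigma_c}$, $\psi(t)$ equals the part of $e^{i\theta}\Psi(-\tau)$ with frequencies $|k|\ge1$. By \eqref{E:Psi},
$$|\hat\eta(k)|=c_1|k|^{2a-1}+O(1)\,,\qquad c_1=\rho^pe^{-\pi b/2}|\Gamma(\tfrac12-z)|\,,$$
because $(1-ir)^{-z-1/2}-(-ir)^{-z-1/2}$ is integrable on $(0,\infty)$. Therefore
$$\int_{|k|\ge1}|k|^{2\sigma_c}|\hat\Psi(k,-\tau)|^2\,dk=\int_{|k|\ge\sqrt\tau}|k|^{2\sigma_c}|\hat\eta(k)|^2\,dk=c_1^2\,|\log\tau|+O(1)\,.$$
This is the second assertion, with $c_*=c_1/\sqrt{2\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stable}]
(1) Let $T_n=T(\psi_{0,n})$. For each $t$, $q_0(t)$ is a bounded linear functional of $\psi_0\in X$. By \eqref{E:free}, the functions $q_{0,n}$ are equicontinuous. So $q_{0,n}\to q_0$ locally uniformly. It follows that $\liminf T_n\ge T$, and that $q_n\to q$ locally uniformly on $[0,T)$. This settles the case $T=\infty$.

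Otherwise, rescale so that $T=1$. Given $0<\epsilon\le\epsilon_0$, use \eqref{E:history-limit} to fix $s_1$ with $\|\varphi^{s_1}-\varphi_{1,0}\|_{L^\infty}<\epsilon$. Form the forcing \eqref{E:history} with $q_n,q_{0,n}$ in place of $q,q_0$, keeping the same $\tau_1$ and $\theta_1$. It involves $q_n$ only on $[0,t_1]$, so it converges uniformly to $\varphi^{s_1}$. For large $n$, Proposition \ref{P:stability} then gives $|T_n-1|\le C\epsilon\tau_1$, and shows that the phases of $\psi_n$ and of $\psi$ are both within $C\epsilon$ of $e^{i\theta_1}$. As $\epsilon$ is arbitrary, (1) follows.

(2) We use the local virial identity of \cite[\S2]{HL1}. If $\phi$ is smooth and even, is bounded together with its derivatives, and equals $x^2$ near $0$, then $H^1$ solutions satisfy
$$\partial_t^2\int\phi|\psi|^2=4\int\phi''|\psi_x|^2-4|q|^{p+1}-\int\phi''''|\psi|^2\,.$$
Choose such a $\phi$ with $\phi''\le2$. By conservation of mass and energy, $\int\phi|\psi|^2$ is bounded, and
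$$\partial_t^2\int\phi|\psi|^2\le C-\frac{4(p-3)}{p+1}|q|^{p+1}\,.$$
Testing against translates of a nonnegative bump function gives $\int_t^{t+1}|q|^{p+1}\le C$ for all $t\geq 0$.

Suppose that $|q(t_n)|\to\infty$, so that $t_n\to\infty$. Choose $t_n'\in[t_n-1,t_n]$ with $|q(t_n')|\le C$. By energy conservation $\psi(t_n')$ is bounded in $X$, so a subsequence converges weakly. By (1), the limit has infinite lifespan. Hence $q(t_n'+\cdot)$ converges uniformly on $[0,1]$, which is a contradiction. So $q$ is bounded, and the conservation laws bound $\psi$ in $H^1$.
\end{proof}

\end{document}
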